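\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Hilbert's tenth problem in four unknowns]{Hilbert's tenth problem in four unknowns in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all but finitely many prime powers $q$, we show that no algorithm decides whether a polynomial equation in four unknowns has a solution in $\F_q(t)$. The same holds over $\F_q[t]$, and over $\overline{\F}_p(t)$ for every prime $p$. The proof encodes an entire system of equations in two additive polynomials and tests it with Artin--Schreier covers. As an application, for the same $q$, the existence of a rational point on a regular projective threefold over $\F_q(t)$ is undecidable.
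\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the theorem of Davis, Putnam, Robinson and Matiyasevich (cf.\ \cite{Mat}), no algorithm decides whether a polynomial equation has an integer solution. Matiyasevich and Robinson showed in \cite{MR} that thirteen unknowns in $\mathbb N$ already give an undecidable problem. This was lowered to nine unknowns in $\mathbb N$ (cf.\ \cite{Jon}), and Sun obtained eleven unknowns in $\mathbb Z$ (cf.\ \cite{Sun}). The true threshold is expected to be much smaller: see \cite{Sun} for the conjecture that three unknowns in $\mathbb N$ suffice.

In positive characteristic, undecidability is due to Denef for polynomial rings (cf.\ \cite{Den}), to Pheidas and Videla for $\F_q(t)$ (cf.\ \cite{Phe}, \cite{Vid}), and to Shlapentokh and Eisentr\"ager for all global function fields (cf.\ \cite{Shl}, \cite{Eis}). The recent preprint \cite{ED} treats $k(t)$ for every field $k$ of characteristic $p$. The usual method interprets arithmetic existentially, and it spends new unknowns on each operation. It therefore produces varieties of large dimension, for which resolution of singularities is not known. This is one reason why Poonen's undecidability statement for regular projective varieties over global function fields is conditional (cf.\ \cite{Poo}).

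We address the following problem.

\begin{question}\label{question}
How few unknowns make Hilbert's tenth problem over $\F_q(t)$ undecidable? In particular, can one decide whether a variety of dimension at most three, or a regular projective variety, has a rational point?
\end{question}

Our main theorem shows that four unknowns are enough.

\begin{thm}\label{main}
There is an absolute constant $q_0$ with the following property. Let $q\ge q_0$ be a power of a prime $p$, let $k$ be a field containing $\F_q$, and let $R$ be a ring with
$$\F_q[t]\subseteq R\subseteq k(t).$$
Then no algorithm decides whether a given polynomial in four unknowns with coefficients in $\F_p[t]$ has a zero in $R^4$.
\end{thm}

The theorem applies to $\F_q(t)$ and $\F_q[t]$ for all but finitely many $q$, and to $\overline{\F}_p(t)$ for every $p$. To our knowledge, no bound of comparable size was known for any of these rings.

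The bound is close to the best one can hope for. Over $\F_q(t)$ the problem in one unknown is decidable, and the problem in two unknowns, which concerns curves, is expected to be decidable. We do not settle the case of three unknowns, nor the fields $\F_q(t)$ with $q<q_0$.

Singularities can be resolved in dimension three, and our equations have no rational solutions at infinity. We can therefore answer the second part of Question \ref{question} for $q\ge q_0$, with no unproved hypothesis (cf.\ Section \ref{sec:proj}).

\begin{thm}\label{main2}
Let $q\ge q_0$. No algorithm decides whether a given regular, projective, geometrically integral threefold over $\F_q(t)$ has a rational point.
\end{thm}

The proofs use the fact that a condition of the form $u=z^q-\zeta z$ defines a finite cover, so that it can be imposed without raising the dimension. Only three unknowns vary freely. The first is forced to be a Frobenius power of $t$. The other two are forced to be additive polynomials in $t$, up to constants. One of them stores all the variables of a system of quadratic equations. The other certifies all the equations at once, through the additive form of Hilbert's Theorem~90.

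Several ingredients come from earlier work. The description of the Frobenius powers of $t$ is due to Pheidas \cite{Phe}. Merging several algebraic conditions into one unknown follows the relation-combining theorem of \cite{MR}. Quadratic expressions in additive polynomials modulo $z^q-z$ appear in the work of van der Geer and van der Vlugt \cite{GV}. Forms of the additive group with many points over $\F_p(t)$ were exhibited by Abramovich and Voloch \cite{AV}. For another recent transfer of Hilbert's tenth problem over $\F_p(t)$ to a geometric question, see Boege and Yashfe \cite{BY}.

\section{Preliminary results}

We collect here three elementary tools. Throughout the paper $\bar k$ is an algebraic closure of $k$, and $\Omega:=\bar k(t)$. A prime on an element of $\Omega$ denotes its derivative with respect to $t$.

\subsection{Artin--Schreier equations}

For a power $r$ of $p$ and $\zeta\in\F_r^*$, put
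$$\wp_{r,\zeta}(z):=z^r-\zeta z,\qquad \wp_r:=\wp_{r,1}.$$
The poles of $\wp_{r,\zeta}(z)$ are those of $z$, with orders multiplied by $r$. For $c\in\F_r$ we have
\begin{equation}\label{telescope}
c\,t^{mr^i}-c\,\zeta^i t^m=\wp_{r,\zeta}\Big(c\sum_{j=0}^{i-1}\zeta^{i-1-j}t^{mr^j}\Big).
\end{equation}

\begin{lemma}\label{classes}
Let $u=\sum_e u_et^e\in\bar k[t]$ belong to $\wp_{r,\zeta}(\Omega)$. For every positive integer $m$ not divisible by $r$,
$$\sum_{i\ge0}\zeta^i\,(u_{mr^i})^{1/r^i}=0.$$
\end{lemma}

\begin{proof}
Write $u=\wp_{r,\zeta}(z)$. Then $z=\sum z_et^e$ is a polynomial. We have $u_m=-\zeta z_m$ and $u_{mr^i}=z_{mr^{i-1}}^r-\zeta z_{mr^i}$ for $i\ge1$, so the sum telescopes.
\end{proof}

\subsection{Pheidas' lemma}

The next statement goes back to \cite{Phe}; see also \cite{Vid} and \cite{Eis}. We include a proof, since we need it for arbitrary prime powers.

\begin{lemma}\label{frob}
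Let $r\ge3$ be a power of $p$ and let $x\in\Omega^*$. Both $x-t$ and $1/x-1/t$ belong to $\wp_r(\Omega)$ if and only if $x=t^{r^n}$ for some $n\ge0$.
\end{lemma}

\begin{proof}
If $x=t^{r^n}$, then
\begin{equation}\label{frobwit}
x-t=\wp_r\Big(\sum_{j<n}t^{r^j}\Big),\qquad \frac1x-\frac1t=\wp_r\Big(\sum_{j<n}t^{-r^j}\Big).
\end{equation}
Conversely, assume that the two conditions hold. Then $x$ is not constant, because $x-t$ cannot have a simple pole. If $x=x_1^r$, then $x_1$ satisfies the same conditions. So we may assume that $x$ is not an $r$-th power, and we must show that $x=t$.

Away from $0$ and $\infty$, the order of $x$ is divisible by $r$. Each of $\ord_0x$ and $-\ord_\infty x$ is either $1$ or a positive multiple of $r$. The orders sum to zero and are not all divisible by $r$, so both numbers equal $1$. Hence $x=tw^r$, with $w$ regular at $0$ and $\infty$.

Write $t(w-1)^r=x-t=\wp_r(z)$. Differentiating gives $(w-1)^r=-z'$. At a pole of $w$ of order $m$, the function $z$ has a pole of order $m$, and we obtain $rm\le m+1$. This is impossible, so $w$ is constant. Since $t(w-1)^r$ cannot have a simple pole, $w=1$.
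\end{proof}

\subsection{Turing machines as recurrences}

We use a standard reformulation of the halting problem, based on computation histories (cf.\ \cite{HU}).

\begin{lemma}\label{machine}
There are a finite alphabet $\A\ni0$, a subset $\A_h\subset\A$ and a map $f\colon\A^3\to\A$ for which the following problem is undecidable. Given a word $v$ of length $|v|\ge3$, is there an integer $\nu\ge|v|$ such that the sequence defined by
$$a_0a_1\cdots a_{\nu-1}=v\,0\cdots0,\qquad a_{i+\nu}=f(a_i,a_{i+1},a_{i+2})\quad(i\ge0)$$
contains a letter of $\A_h$?
\end{lemma}

\begin{proof}
Fix a deterministic Turing machine with a one-sided tape and an undecidable halting problem. Let $\A$ consist of the tape symbols, with $0$ as the blank, the pairs (state, tape symbol), and a separator $\#$. Let $\A_h$ consist of the pairs with a halting state.

Put $f(a,\#,c)=\#$. For $b\ne\#$, let $f(a,b,c)$ be the next content of a cell containing $b$ whose neighbours contain $a$ and $c$. Here $\#$ counts as a cell without the head, and $f$ is arbitrary on triples that cannot occur.

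Take for $v$ the word $0\#$ followed by an initial configuration. The sequence is then $0\#C_0\#C_1\#\cdots$, where $C_j$ is the configuration after $j$ steps on a tape of length $\nu-2$. If the head leaves this tape, it disappears. Thus a letter of $\A_h$ occurs for some $\nu$ exactly when the machine halts.
\end{proof}

We call $v$ \emph{accepted} if the answer is positive. The triple $(\A,\A_h,f)$ is fixed from now on, independently of $p$ and $q$.

\section{Undecidability in four unknowns}\label{sec:four}

In this section we deduce Theorem \ref{main} from the undecidability of a bilinear problem, which is established in Section \ref{sec:bilinear}. We assume $q\ge3$ and fix a generator $\zeta$ of $\F_q^*$.

\begin{definition}\label{datum}
A \emph{datum} consists of an integer $M\ge1$ and polynomials $h_{ij}\in\F_q[X]$, for $0\le i,j\le2$. It is \emph{solvable} if there are a positive multiple $n$ of $M$ and polynomials
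$$w_0=X^n-1,\qquad w_1\in\F_q[X^M],\qquad w_2\in\F_q[X]$$
such that $X^nw_i(1/X)=-w_i(X)$ for all $i$, and
\begin{equation}\label{bilinear}
\sum_{i,j}h_{ij}(X)\,w_i(\zeta/X)\,w_j(X)=0.
\end{equation}
\end{definition}

\begin{thm}\label{bilinearthm}
There is an absolute constant $q_0$ such that, for every prime power $q\ge q_0$, the solvability of a datum is undecidable.
\end{thm}

We translate Definition \ref{datum} into Artin--Schreier equations by means of two lemmas. The first one produces the polynomials $w_i$.

\begin{lemma}\label{additive}
Let $r\ge3$ be a power of $p$, let $n\ge 0$ and put $\tilde x=t^{r^n}$. Suppose that $y\in\Omega$ satisfies
\begin{equation}\label{addcond}
t\,y^{r^l}+\tilde x^{\,r^l}y\in\wp_r(\Omega)\qquad\text{for }l=1,2.
\end{equation}
Then
$$y=\gamma+\sum_{i=0}^na_it^{r^i},\qquad\text{with }\gamma\in\bar k,\quad a_i\in\F_r,\quad a_{n-i}=-a_i.$$
Conversely, every such $y$ with $\gamma=0$ satisfies \eqref{addcond}, with preimages under $\wp_r$ in $\F_p[a_0,\dots,a_n][t]$.
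\end{lemma}

\begin{proof}
Write $ty^r+\tilde x^ry=\wp_r(z)$. Differentiating gives
$$y^r=-\tilde x^ry'-z'.$$
If $y$ had a pole of order $m$ at a finite point, then $z$ would have a pole of order at most $m$ there, and $rm\le m+1$. Hence $y$ is a polynomial. We may assume $y\ne0$. Let $S$ be the set of exponents occurring in $y$.

Fix $l\in\{1,2\}$. The exponents of $ty^{r^l}$ are the numbers $1+r^le$ with $e\in S$. They are distinct and not divisible by $r$. By Lemma \ref{classes}, for each $e\in S$ there is $e^*\in S$ with
\begin{equation}\label{match}
e^*+r^{n+l}=r^j(1+r^le)\qquad\text{for some }j\ge0.
\end{equation}
For $l=1$ and $e=\max S$ this gives $(r-1)e<r^{n+1}$. So each nonzero element of $S$ can be written uniquely as $r^im$, with $0\le i\le n$ and $r\nmid m$. Define $\varphi_l\colon S\to\mathbb Q$ by
$$\varphi_l(r^im)=r^{n-i}+\frac{m-1}{r^l},$$
and by $\varphi_l(0)=0$ if $0\in S$. Then \eqref{match} says that $\varphi_l(e^*)=e$. Thus $\varphi_l(S)\supseteq S$, and $\varphi_l$ is a permutation of the finite set $S$. It follows that
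$$0=\sum_{e\in S}\big(\varphi_1(e)-\varphi_2(e)\big)=\Big(\frac1r-\frac1{r^2}\Big)\sum_{r^im\in S\setminus\{0\}}(m-1).$$
Every $m$ therefore equals $1$, and $y=\gamma+\sum_{i=0}^na_it^{r^i}$ with $a_i\in\bar k$.

Lemma \ref{classes}, applied to the exponent $1+r^{i+l}$, now gives
$$a_i^{r^l}+a_{n-i}^{1/r^{n-i}}=0\qquad(l=1,2).$$
Hence $a_i^r=a_i^{r^2}$, so all the $a_i$ lie in $\F_r$, and $a_{n-i}=-a_i$.

For the converse, \eqref{telescope} reduces the expression in \eqref{addcond} to $\sum_i(a_i+a_{n-i})t^{1+r^{i+l}}=0$.
\end{proof}

For $g=\sum g_iX^i\in\F_q[X]$, put $g*u:=\sum g_iu^{q^i}$. This is $\F_q$-linear in $u$, and $g*(h*u)=(gh)*u$. The second lemma expresses products of polynomials.

\begin{lemma}\label{product}
Let $f_\mu,g_\mu\in\F_q[X]$ and $\beta_\mu,\gamma_\mu\in\bar k$ be finite families, and put
$$H(X)=\sum_\mu f_\mu(\zeta/X)\,g_\mu(X),\qquad U=\sum_\mu(f_\mu*t+\beta_\mu)(g_\mu*t+\gamma_\mu).$$
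\begin{enumerate}
\item If $U\in\wp_{q,\zeta}(\Omega)$, then $H(X)+H(\zeta/X)=0$.
\item If $H=0$ and all $\beta_\mu,\gamma_\mu$ vanish, then $U\in\wp_{q,\zeta}(\F_q[t])$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=\sum_{e\in\mathbb Z}H_eX^e$. A pair of monomials $(X^i,X^j)$ contributes $\zeta^iX^{j-i}$ to $H$ and $t^{q^i+q^j}$ to $U$. By \eqref{telescope}, the latter is congruent to $\zeta^{\min(i,j)}t^{1+q^{|i-j|}}$ modulo the $\F_q$-vector space $\wp_{q,\zeta}(\F_q[t])$. Hence
$$U\equiv H_0t^2+\sum_{e>0}(H_e+\zeta^{-e}H_{-e})\,t^{1+q^e}+U_1.$$
Here $U_1$ is a combination of $1$ and the monomials $t^{q^i}$, and it is zero if all $\beta_\mu,\gamma_\mu$ vanish. This proves (2).

Since $q\ge3$, the numbers $1+q^e$ with $e\ge0$ are not divisible by $q$, and they differ from $1$. Under the hypothesis of (1), Lemma \ref{classes} gives $H_0=0$ and $H_e+\zeta^{-e}H_{-e}=0$ for all $e>0$. The coefficient of $X^e$ in $H(\zeta/X)$ is $\zeta^{-e}H_{-e}$, so (1) follows.
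\end{proof}

\begin{construction}\label{system}
Given a datum, put $r=q^M$. Take unknowns $x\neq0$, $y_1$, $y_2$, and abbreviate
$$\tilde x=x^r,\qquad y_0=\tilde x-t.$$
Let $\Sigma$ be the following system of ten equations, each of which has its own auxiliary unknown. The first two equations are
\begin{equation}\label{Sa}
\wp_r(z_0)=\frac1x-\frac1t,\qquad \wp_r(z_1)=x-t.
\end{equation}
The unknowns $z_2,\dots,z_7$ are assigned to the six equations
\begin{equation}\label{Sb}
\wp_Q(z_\bullet)=t\,y_i^{Q^l}+\tilde x^{\,Q^l}y_i,\qquad (i,Q)\in\{(1,q),(1,r),(2,q)\},\quad l=1,2.
\end{equation}
The last two equations are
\begin{equation}\label{Sc}
\wp_{q,\zeta}(z_{8+l})=\sum_{i,j=0}^2y_i\cdot\big((X^lh_{ij})*y_j\big),\qquad l=0,1.
\end{equation}
\end{construction}

\begin{proposition}\label{equiv}
If $\Sigma$ has a solution in $\Omega$, then the datum is solvable. If the datum is solvable, then $\Sigma$ has a solution in $\F_q(t)$ for which $x$, $y_1$, $y_2$, $xz_0$ and $z_1,\dots,z_9$ lie in $\F_q[t]$.
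\end{proposition}

\begin{proof}
Take a solution in $\Omega$. By Lemma \ref{frob}, $\tilde x=t^{q^n}$ for a positive multiple $n$ of $M$. Thus $y_0=w_0*t$ with $w_0=X^n-1$.

Lemma \ref{additive}, applied to \eqref{Sb} with $Q=q$, gives $y_i=w_i*t+\gamma_i$ for $i=1,2$, where $\gamma_i\in\bar k$, $w_i\in\F_q[X]$ and $X^nw_i(1/X)=-w_i(X)$. The same lemma with $Q=r$ shows that $w_1\in\F_q[X^M]$.

Let $H$ be the left hand side of \eqref{bilinear}. Applying Lemma \ref{product}(1) to the two equations \eqref{Sc}, we get
$$H(X)+H(\zeta/X)=0,\qquad XH(X)+(\zeta/X)H(\zeta/X)=0.$$
Hence $(X-\zeta/X)H=0$, so $H=0$ and the datum is solvable.

Conversely, given $n,w_1,w_2$, put $x=t^{q^{n-M}}$ and $y_i=w_i*t$. The auxiliary unknowns are provided by \eqref{frobwit}, Lemma \ref{additive} and Lemma \ref{product}(2).
\end{proof}

It remains to replace the ten auxiliary unknowns by a single one.

\begin{proof}[Proof of Theorem \ref{main}]
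Set $z_*=(tx)^pz_0$. The first equation of \eqref{Sa} becomes
$$z_*^r-(tx)^{p(r-1)}z_*=(tx)^{pr-1}(t-x).$$
Together with the other nine equations, it defines a finite free algebra over $\F_q[t,x,y_1,y_2]$. Put $\lambda=t+x^p$, and let $\Phi(x,y_1,y_2,z)$ be the characteristic polynomial, in the variable $z$, of the element
\begin{equation}\label{primitive}
z_*+\sum_{l=1}^9\lambda^{1+pl}z_l.
\end{equation}
The polynomial $\Phi$ has coefficients in $\F_q[t]$ and is computable from the datum. If the datum is solvable, then $\Phi$ has a zero in $\F_q[t]^4$ by Proposition \ref{equiv}.

Conversely, let $(x,y_1,y_2,z)\in\Omega^4$ be a zero of $\Phi$. Then $z$ has the form \eqref{primitive} for some roots $z_*,z_1,\dots,z_9$ of the ten equations. These roots are separable over $\Omega$; when $x=0$ we have $z_*=0$. An element of the absolute Galois group of $\Omega$ changes $z_*$ by $c_0(tx)^p$ and $z_l$ by $c_l$, for some constants $c_0,\dots,c_9\in\bar k$. Since it fixes $z$,
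$$c_0(tx)^p+\lambda\sum_{l=1}^9c_l\lambda^{pl}=0.$$
Differentiating and using $\lambda'=1$, we get $\sum c_l\lambda^{pl}=0$. As $\lambda$ is not constant, $c_1=\dots=c_9=0$, and then $c_0(tx)^p=0$. Thus all ten roots lie in $\Omega$. The equation $\wp_r(z_1)=x-t$ forces $x\ne0$, so $\Sigma$ has a solution in $\Omega$, and the datum is solvable.

Finally, replace $\Phi$ by the product of its conjugates under $\operatorname{Gal}(\F_q/\F_p)$, which has coefficients in $\F_p[t]$. If a conjugate of $\Phi$ has a zero in $\Omega^4$, so does $\Phi$: apply a power of the Frobenius automorphism of $\bar k$, keeping $t$ fixed. Hence the product has a zero in $R^4$ if and only if the datum is solvable. We conclude by Theorem \ref{bilinearthm}.
\end{proof}

\section{The bilinear problem}\label{sec:bilinear}

We now prove Theorem \ref{bilinearthm}. We first construct undecidable quadratic systems in $O(\log q)$ unknowns. We then show that any quadratic system in at most a constant times $q^{1/3}$ unknowns can be encoded in a datum.

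Let $F=\F_q(s)$, and let $\OO\subset F$ be the local ring at $s=\infty$. By a \emph{quadratic system} we mean a finite set of polynomial equations of degree at most two with coefficients in $F$.

\begin{proposition}\label{small}
There is an absolute constant $C$ such that, for every prime power $q>\max(|\A|,2)$ and some $d\le C\log q$, no algorithm decides whether a quadratic system in $d$ unknowns has a solution in $\OO^d$.
\end{proposition}

\begin{proof}
Identify $\A$ with $\{0,1,\dots,|\A|-1\}$, and write $[a_0a_1\cdots]=\sum a_jq^j$. For a word $u=abc\in\A^3$, put $\chi_u=0$ if $a\in\A_h$, and $\chi_u=1$ otherwise. Given a word $v$ of length at least three, consider the following conditions on unknowns $x\in F^*$ and $E_u\in F$, for $u\in\A^3$:
\begin{gather}
x-s\in\wp_q(F),\qquad \frac1x-\frac1s\in\wp_q(F),\qquad s^{q^{|v|-1}}/x\in\OO,\label{inner1}\\
\sum_{u=abc}\Big(s^{[u]}E_u^{q^3}-\chi_u\,s^{[bc]}x^{f(u)}E_u^{q^2}\Big)=s^{[v]}.\label{inner2}
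\end{gather}
We claim that they can be satisfied if and only if $v$ is accepted.

By Lemma \ref{frob} and \eqref{frobwit}, condition \eqref{inner1} means that $x=s^{q^{\nu-1}}$ for some $\nu\ge|v|$. Fix such a $\nu$, and consider an integer $e=[u]+q^3m$, with $u=abc$ and $m\ge0$. If $\chi_u=0$, we call $e$ terminal. If $\chi_u=1$, we define its successor to be
$$[bc]+q^2m+f(u)q^{\nu-1}.$$
Let $B$ be the set of integers which reach a terminal one after finitely many, possibly zero, passages to the successor. With the notation of Lemma \ref{machine}, the successor of $[a_i\cdots a_{i+\nu-1}]$ is $[a_{i+1}\cdots a_{i+\nu}]$ as long as $a_i\notin\A_h$. It is therefore enough to show that \eqref{inner2} is solvable if and only if $[v]\in B$.

The left hand side of \eqref{inner2} is $\F_q$-linear in the $E_u$. A monomial $s^m$ in $E_u$ contributes $s^e$ if $e=[u]+q^3m$ is terminal. Otherwise it contributes $s^e-s^{e_+}$, where $e_+$ is the successor of $e$. If $[v]\in B$, summing these contributions along the trajectory of $[v]$ gives a solution.

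Conversely, take a solution. We first show that the $E_u$ are polynomials. Suppose that their largest pole order at some $\alpha\in\overline{\F}_q$ is $m\ge1$, and write $E_u=(s-\alpha)^{-m}g_u$. Modulo $(s-\alpha)^{q^3}$, the function $\sum s^{[u]}g_u^{q^3}$ equals $\sum s^{[u]}g_u(\alpha)^{q^3}$. This is a nonzero polynomial of degree less than $|\A|q^2<q^3$. Hence $\sum s^{[u]}E_u^{q^3}$ has a pole at $\alpha$ of order greater than
$$q^3m-|\A|q^2\ge q^2m.$$
The other terms of \eqref{inner2} have poles of order at most $q^2m$, which is a contradiction.

Now apply to \eqref{inner2} the linear functional $\sum c_es^e\mapsto\sum_{e\notin B}c_e$ on $\F_q[s]$. It kills the contribution of each monomial, so it kills $s^{[v]}$. Thus $[v]\in B$, and the claim is proved.

It remains to rewrite \eqref{inner1} and \eqref{inner2} as a quadratic system over $\OO$. Introduce unknowns for $1/x$ and for the two preimages under $\wp_q$. Introduce further unknowns for all the powers of unknowns that occur, computing them by repeated squaring and multiplication. The equations then have degree at most two in $O(\log q)$ unknowns. The word $v$ enters only through the coefficients.

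Write all these unknowns as fractions with numerators in $\OO$ and a common denominator $\xi_0\in\OO$, and clear denominators. The degrees remain at most two. If $x=\xi_1/\xi_0$, the last condition of \eqref{inner1} becomes $s^{q^{|v|-1}}\xi_0=\eta_1\xi_1$ with $\eta_1\in\OO$. Finally, $\xi_0\ne0$ is equivalent to the existence of $\eta_2,\eta_3\in\OO$ with
$$\xi_0\eta_2=\eta_3^2-\eta_3-1/s.$$
Indeed, the right hand side never vanishes, because $1/s$ has a simple pole at $0$. By Hensel's lemma, it takes values of arbitrarily large order at $\infty$.
\end{proof}

We now set up the encoding. Put $N=q-1$, let $M$ be a positive integer prime to $N$, and let $E=\F_q(X)$. Consider the automorphisms of $E$ given by
$$\iota(X)=1/X,\qquad \rho(X)=\zeta/X,\qquad\sigma(X)=\zeta X.$$
They generate a dihedral group of order $2N$, whose fixed field is $\F_q(\eta)$, where $\eta=X^N+X^{-N}$. Put
$$Z=X^M,\qquad E_1=\F_q(Z),\qquad s=Z^N+Z^{-N},\qquad \delta=Z^N-Z^{-N}.$$
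This embeds $F$ in $\F_q(\eta)$, and $1,\eta,\dots,\eta^{M-1}$ is a basis of $\F_q(\eta)$ over $F$. The elements of $\OO$ become regular at $X=0$ and $X=\infty$. Finally, put
$$\Tr=\sum_{i=0}^{N-1}\sigma^i,\qquad \psi=(1-\iota)\circ\Tr.$$
The map $\psi$ is $\F_q(\eta)$-linear. Its kernel is described by a dihedral form of Hilbert's Theorem~90.

\begin{lemma}\label{ninety}
We have $\psi(E_1)=\delta F$ and $\ker\psi=E^\iota+E^\rho$.
\end{lemma}

\begin{proof}
Since $M$ is prime to $N$, the restriction of $\sigma$ to $E_1$ has order $N$. Thus $\Tr(E_1)=\F_q(Z^N)=F\oplus Z^NF$, and the first assertion follows.

Both $\iota$ and $\rho$ commute with $\Tr$, and they agree on its image $\F_q(X^N)$. Hence $\psi$ vanishes on $E^\iota$ and on $E^\rho$. Over $\F_q(\eta)$, these two fields have dimension $N$ and their intersection has dimension one. Their sum therefore has codimension one in $E$. Since $\psi\neq0$, the sum is the whole kernel.
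\end{proof}

The next lemma is a version of Kronecker's substitution.

\begin{lemma}\label{kronecker}
Assume $N>4d^3+2d$. For $1\le\alpha\le d$ put $m_\alpha=\alpha+2d\alpha^2$, and for $\xi\in F^d$ put
$$a_\xi=s^{-1}\sum_{\alpha=1}^d\xi_\alpha\,(Z^{m_\alpha}+Z^{-m_\alpha})\in E_1^\iota.$$
\begin{enumerate}
\item The function $a_\xi$ is regular at $X=0$ and $X=\infty$ if and only if $\xi\in\OO^d$.
\item Every polynomial in $\xi$ of degree at most two over $F$ has the form $\ell\big(a_\xi,\,a_\xi\rho(a_\xi)\big)$, for some $F$-affine map $\ell\colon E_1\times E_1\to F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\deg$ denote the order of pole at $Z=\infty$. The degrees of the elements of $F^*$ are multiples of $N$. Consequently, elements of $E_1$ whose degrees are distinct modulo $N$ are linearly independent over $F$, and no leading terms cancel in their linear combinations.

Put $e_\alpha=Z^{m_\alpha}+Z^{-m_\alpha}$. The $m_\alpha$ are distinct and satisfy $0<m_\alpha<N$. So the $e_\alpha$ are linearly independent, and $\deg a_\xi\le0$ if and only if $\deg\xi_\alpha\le N-m_\alpha$ for all $\alpha$. The last condition says that $\xi_\alpha\in\OO$. Since $a_\xi$ is $\iota$-invariant, this proves (1).

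For (2), write
$$s^2a_\xi\,\rho(a_\xi)=\sum_{\alpha\le\beta}\xi_\alpha\xi_\beta\,e_{\alpha\beta},$$
where $e_{\alpha\alpha}=e_\alpha\rho(e_\alpha)$ and $e_{\alpha\beta}=e_\alpha\rho(e_\beta)+e_\beta\rho(e_\alpha)$ for $\alpha<\beta$. Let $\omega=\zeta^M$, which has order $N$. The coefficient of $Z^{m_\alpha+m_\beta}$ in $e_{\alpha\beta}$ is $\omega^{-m_\alpha}$ if $\alpha=\beta$, and $\omega^{-m_\alpha}+\omega^{-m_\beta}$ if $\alpha<\beta$. In the second case it is nonzero, because $0<2(m_\beta-m_\alpha)<N$. Hence
$$0<\deg e_{\alpha\beta}=m_\alpha+m_\beta<N.$$
The sum $m_\alpha+m_\beta$ determines $\alpha+\beta$, by reduction modulo $2d$, and then $\alpha^2+\beta^2$. So these degrees are distinct, and the $e_{\alpha\beta}$ are linearly independent. Thus each $\xi_\alpha$ is an $F$-linear function of $a_\xi$, and each $\xi_\alpha\xi_\beta$ is an $F$-linear function of $a_\xi\rho(a_\xi)$.
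\end{proof}

\begin{proposition}\label{compress}
Assume $q-1>4d^3+2d$. From a quadratic system $\mathcal S$ in $d$ unknowns one can compute a datum which is solvable if and only if $\mathcal S$ has a solution in $\OO^d$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ consist of $m$ equations, and choose $M\ge m+2N$ prime to $N$. All the choices below are made by linear algebra over $F$, so they are effective.

Since $[E_1:F]=2N$, the subspace $\{a_\xi:\xi\in F^d\}$ of $E_1$ is cut out by at most $2N$ linear equations. By Lemma \ref{kronecker}(2), there are $F$-affine maps $\ell_0,\dots,\ell_{M-1}$ with the following property: an element $a\in E_1$ satisfies $\ell_j(a,a\rho(a))=0$ for all $j$ if and only if $a=a_\xi$ for a solution $\xi\in F^d$ of $\mathcal S$.

By Lemma \ref{ninety}, $\delta^{-1}\psi$ is a nonzero $F$-linear form on the field $E_1$. Every $F$-linear form on $E_1$ is therefore of the shape $u\mapsto\delta^{-1}\psi(cu)$. So we can write
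$$\ell_j(u_1,u_2)=\delta^{-1}\psi(c_{j0}+c_{j1}u_1+c_{j2}u_2),\qquad c_{ji}\in E_1.$$
Put $c_i=\sum_j\eta^jc_{ji}$ and $G(a)=c_0+c_1a+c_2\,a\rho(a)$. For $a\in E_1$ we have
$$\psi(G(a))=\delta\sum_{j=0}^{M-1}\eta^j\,\ell_j\big(a,a\rho(a)\big).$$
The $\eta^j$ are linearly independent over $F$, so
\begin{equation}\label{keyeq}
\psi(G(a))=0\iff a=a_\xi\text{ for a solution }\xi\in F^d\text{ of }\mathcal S.
\end{equation}

Using Lemma \ref{ninety} again, choose an $F$-linear map $L\colon E\to E^\iota$ such that $g-L(g)\in E^\rho$ for all $g\in\ker\psi$. The function $L(G(a_\xi))$ is a polynomial in $\xi$ with coefficients in $E^\iota$. Choose $\kappa\ge0$ such that these finitely many coefficients become regular at $X=0$ and $X=\infty$ after division by $s^\kappa$.

Consider the equation
\begin{equation}\label{final}
(1-\rho)\big(G(a)-s^\kappa b\big)=0.
\end{equation}
Since $s$ and $a\rho(a)$ are $\rho$-invariant, it reads
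$$(c_0-\rho c_0)+c_1a-\rho(c_1)\rho(a)+(c_2-\rho c_2)\,a\rho(a)-s^\kappa b+s^\kappa\rho(b)=0.$$
Substitute $a=w_1/w_0$ and $b=w_2/w_0$, multiply by $w_0\rho(w_0)$, and clear the denominators of the coefficients. We obtain an equation $\sum h_{ij}\rho(w_i)w_j=0$ with $h_{ij}\in\F_q[X]$. Our datum is $(M,(h_{ij}))$.

Suppose that the datum is solvable. Then $a=w_1/w_0\in E_1^\iota$ and $b=w_2/w_0\in E^\iota$ are regular at $0$ and $\infty$, and they satisfy \eqref{final}. Hence $G(a)\in E^\iota+E^\rho=\ker\psi$. By \eqref{keyeq} and Lemma \ref{kronecker}(1), the system $\mathcal S$ has a solution in $\OO^d$.

Conversely, let $\xi\in\OO^d$ solve $\mathcal S$, and put $a=a_\xi$ and $b=s^{-\kappa}L(G(a))$. These functions are $\iota$-invariant and regular at $0$ and $\infty$. They satisfy \eqref{final}, by \eqref{keyeq} and the choice of $L$. Their denominators are prime to $X$, so they divide $w_0=X^n-1$ for some positive multiple $n$ of $M$. The polynomials $w_1=w_0a$ and $w_2=w_0b$ then meet all the requirements of Definition \ref{datum}.
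\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinearthm}]
Choose $q_0>\max(|\A|,2)$ such that $q-1>4(C\log q)^3+2C\log q$ for all $q\ge q_0$, and combine Propositions \ref{small} and \ref{compress}.
\end{proof}

\begin{rmk}
The number of equations that a datum can encode is unlimited, since $M$ is arbitrary. The number of unknowns is limited by the order $q-1$ of $\zeta$. This is why the method needs $q$ to be large.
\end{rmk}

\section{Rational points on regular projective threefolds}\label{sec:proj}

In this section we prove Theorem \ref{main2}. Put $K=\F_q(t)$. We use resolution of singularities in dimension three (cf.\ \cite{CP}), in the following form.

\begin{thm}[Cossart--Piltant]\label{resolution}
For every integral projective threefold $Y$ over $K$ there is a projective birational morphism $W\to Y$ with $W$ regular.
\end{thm}

We also use the lemma of Lang and Nishimura (cf.\ \cite{Nis}). A regular $K$-point of an integral $K$-variety is the centre of a valuation of the function field which is trivial on $K$ and has residue field $K$. In particular, it gives a $K$-point on every proper birational model.

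Given a datum, let $V$ be the affine $K$-scheme defined by the system $\Sigma$ of Construction \ref{system}. It is finite and \'etale over $\mathbb G_m\times\mathbb A^2$, so it is smooth of pure dimension three. The next lemma shows that compactifying $V$ creates no unwanted points.

\begin{lemma}\label{boundary}
Let $V_0$ be an irreducible component of $V$, and let $W$ be a regular projective model of $V_0$. Then $W(K)\ne\emptyset$ if and only if $V_0(K)\ne\emptyset$.
\end{lemma}

\begin{proof}
Since $V_0$ is smooth, a $K$-point of $V_0$ gives one of $W$.

Conversely, a $K$-point of $W$ gives a valuation ring $A\supset K$ of $K(V_0)$, with maximal ideal $\mathfrak m$ and residue field $K$. It is enough to prove that $x$, $1/x$, $y_1$ and $y_2$ belong to $A$. The $z_l$ are then integral over $A$, so they belong to $A$, and reduction modulo $\mathfrak m$ gives a $K$-point of $V_0$.

Suppose that $x\in\mathfrak m$. Then $z_1\in A$, and \eqref{Sa} gives $-t\in\wp_r(K)$. This is impossible, since $t$ has a simple pole. In the same way, $1/x\in\mathfrak m$ would give $-1/t\in\wp_r(K)$. Hence $x$ is a unit of $A$.

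Suppose next that $y=y_i\notin A$ for some $i\in\{1,2\}$, so that $1/y\in\mathfrak m$. One of the equations \eqref{Sb} has the form $z^q-z=ty^q+\tilde x^qy$. Dividing by $y^q$, we get
$$(z/y)^q-y^{1-q}(z/y)=t+\tilde x^qy^{1-q}.$$
Thus $z/y\in A$, and its residue is a $q$-th root of $t$ in $K$. This is again impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that such an algorithm exists, and take a datum. By Proposition \ref{equiv}, the datum is solvable if and only if $V(K)\ne\emptyset$.

Compute the irreducible components of $V$ and discard those which are not geometrically irreducible. Being smooth, the discarded components have no $K$-points. For each remaining component $V_0$, enumerate the blow-ups of its projective closure along nonzero ideal sheaves until a regular one $W$ is found. Regularity can be tested by the Jacobian criterion, with the derivation $\partial/\partial t$ included. The search terminates by Theorem \ref{resolution}, because a projective birational morphism is a blow-up.

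Each $W$ is a regular, projective, geometrically integral threefold, so the algorithm decides whether $W(K)$ is empty. By Lemma \ref{boundary}, this decides whether the datum is solvable, contradicting Theorem \ref{bilinearthm}.
\end{proof}

\end{document}
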